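\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\Flbar}{\overline{\F}_\ell}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Bbf}{\mathbf{B}}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\Mbf}{\mathbf{M}}
\newcommand{\Sbf}{\mathbf{S}}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\Dsf}{\mathsf{D}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\GalQ}{\mathrm{Gal}_{\Q}}
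\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tor}{\mathrm{tor}}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theointro}{Theorem}
\numberwithin{equation}{subsection}

\begin{document}

\title{The Galois action on the integral cohomology\\ of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the Galois action on the étale cohomology of Siegel modular varieties with torsion or $\ell$-adic coefficients, for every genus $n$, level, degree and prime $\ell$.
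Each system of Hecke eigenvalues in this cohomology, modulo $\ell$ or in characteristic zero, has a $\GSpin_{2n+1}$-valued Galois representation, and all Galois constituents of its eigenspace occur in the associated spin representation.
More precisely, the Hecke algebra of the cohomology complex carries a determinant of dimension $2^n$, with no nilpotent ideal to divide by, and the Galois action on the complex satisfies its Cayley--Hamilton identity.
Multiplicities aside, this is an integral form of Kottwitz' conjecture.
It rests on a lifting theorem: a relation between Hecke and Galois operators that holds on cusp forms of a suitable auxiliary level holds on the whole complex modulo $\ell^k$.
The geometric input is that a fixed polynomial in a diamond operator at an auxiliary prime kills cohomology below the middle degree.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an integer $n \geq 1$ and a prime number $\ell$, and put $\Gbf = \mathbf{GSp}_{2n}$ and $d = n(n+1)/2$.
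Each open subgroup $K$ of $\Gbf(\Zhat)$ determines a finite étale cover $\Acal_{n,K}$ of the moduli stack $\Acal_n$ of principally polarized abelian varieties over $\Q$. It has dimension $d$.
Choose a multiple $N \geq 3$ of $\ell$ such that $K$ contains the principal congruence subgroup $K(N)$.
By a coefficient system we mean a continuous representation $V$ of the image of $K$ in $\prod_{p \mid N} \Gbf(\Z_p)$, either on a finite $\Z_\ell$-module or on a finite-dimensional vector space over $\Flbar$ or $\Qlbar$.
The groups
\begin{equation} \label{eq:coh}
  H^i(\Acal_{n,K,\Qbar}, V) \quad \text{and} \quad H^i_c(\Acal_{n,K,\Qbar}, V)
\end{equation}
have commuting actions of $\GalQ = \Gal(\Qbar/\Q)$ and of the unramified Hecke algebra $\Hcal^N$ away from $N$.
Our aim is to express the first action in terms of the second.

For $K = \Gbf(\Zhat)$ and algebraic coefficients of characteristic zero, Taïbi \cite{Taibi} computes the Euler characteristic of \eqref{eq:coh} in terms of spin and half-spin Galois representations, which he constructs along the way.
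We treat each cohomology group separately, in any level, and we include torsion, which the trace formula does not control.
A character $\xi$ of $\Hcal^N$ with values in an algebraically closed field $F$ gives, for each prime $p \nmid N$, a semisimple conjugacy class $c_p(\xi)$ in $\GSpin_{2n+1}(F)$ (Section \ref{sec:Satake}).

\begin{theointro}[Section \ref{sec:proof1}] \label{thm:1}
  Let $F$ be $\Flbar$ or $\Qlbar$, let $V$ be a coefficient system over $F$, and let $H$ be one of the groups \eqref{eq:coh}.
  Let $\xi: \Hcal^N \to F$ be a character whose generalized eigenspace $H_\xi$ is non-zero.
  \begin{enumerate}
  \item There is a continuous completely reducible morphism $\rho_\xi: \GalQ \to \GSpin_{2n+1}(F)$ such that, for every prime $p \nmid N$, $\rho_\xi$ is unramified at $p$ and the semisimple part of $\rho_\xi(\Frob_p)$ lies in $c_p(\xi)$.
  \item Every irreducible subquotient of the $\GalQ$-module $H_\xi$ is a subquotient of $\spin \circ \rho_\xi$.
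  \end{enumerate}
\end{theointro}

No condition is placed on $\ell$, on $i$ or on $\xi$. In particular $\xi$ may be Eisenstein, and it need not lift to characteristic zero in level $K$.
One consequence is that no irreducible Galois representation of dimension greater than $2^n$ occurs in the mod $\ell$ cohomology of any Siegel modular variety of genus $n$.

\subsection{An integral form of Kottwitz' conjecture}

Kottwitz' conjecture \cite[\S 10]{Kottwitz} predicts that a Hecke eigenspace in intersection cohomology is a sum of direct factors of $\spin \circ \rho_\xi$, with multiplicities governed by endoscopy.
Over a Hecke algebra which is not a field there may be no representation $\spin \circ \rho$.
Its substitute is a determinant in the sense of Chenevier \cite{Che}, and the substitute for being built from $\spin \circ \rho$ is the Cayley--Hamilton identity (Section \ref{sec:det}).

\begin{theointro}[Theorem \ref{thm:det}] \label{thm:2}
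  Let $V$ be a finite coefficient system killed by $\ell^k$.
  Let $C$ be $R\Gamma(\Acal_{n,K,\Qbar}, V)$ or $R\Gamma_c(\Acal_{n,K,\Qbar}, V)$, and let $\T$ be the image of $\Hcal^N$ in the ring $\End(C)$ of endomorphisms of $C$ in the derived category of $\Z/\ell^k$-modules.
  \begin{enumerate}
  \item There is a unique continuous determinant $D: \T[\GalQ] \to \T$ of dimension $2^n$, unramified away from $N$, for which the characteristic polynomial of $\Frob_p$ is the spin Hecke polynomial at $p$ for all $p \nmid N$.
  \item The morphism $\T[\GalQ] \to \End(C)$ vanishes on the Cayley--Hamilton ideal of $D$.
  \end{enumerate}
\end{theointro}

At a maximal ideal $\mfrak$ where $D$ is residually absolutely irreducible, it follows that each $H^i(C)_\mfrak$ is the tensor product of a $\T_\mfrak$-module with a Galois representation which is free of rank $2^n$ over $\T_\mfrak$ (Corollary \ref{cor:tensor}).

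\subsection{Lifting torsion together with its Galois action}

Write $Y_N$ for $\Acal_{n,K(N),\Qbar}$.
For a regular dominant weight $\lambda$ let $S_\lambda(N)$ be the cuspidal part of $H^d(Y_N, V_\lambda \otimes \Q_\ell)$.
Both theorems are deduced from the next one.

\begin{theointro}[special case of Theorem \ref{thm:lift}] \label{thm:3}
  Given $N$, $k$ and a regular weight $\lambda$, there is a multiple $N'$ of $N$ such that every element of $\Hcal^{N'}[\GalQ]$ which annihilates $S_\lambda(N')$ acts by zero, in the derived category, on $R\Gamma(Y_N, \Z/\ell^k)$ and on $R\Gamma_c(Y_N, \Z/\ell^k)$.
\end{theointro}

The level $N'$ involves a power of $\ell$ and $d+1$ auxiliary primes $q \equiv 1 \bmod \ell^a$, where $a$ depends only on $n$, $\ell$ and $k$.
No condition is imposed on the Frobenius elements at these primes.
For such a prime $q$ we introduce a cyclic cover $Y_1(N,q)$, of degree $\ell^a$, of the Siegel variety with Iwahori level at $q$.
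Let $\gamma$ generate its Galois group.

\begin{theointro}[Theorem \ref{thm:vanish}] \label{thm:4}
  Put $b = (3^n)!$. The operator $(\gamma^b - 1)^d$ annihilates $H^i(Y_1(N,q), \Z/\ell^k)$ for all $i < d$.
\end{theointro}

What matters is that this polynomial does not depend on $N$, $q$, $a$ or $k$.
We realize the cohomology of $Y_N$ as a direct factor of the special fibre of a flat family of complexes with $d+1$ parameters, one for each auxiliary prime.
Theorem \ref{thm:4} shows that the cohomology of the family below degree $d$ is killed by a bounded power of each parameter.
Cohomology above degree $d$ dies in the $\ell$-adic tower, by theorems of Scholze and of Hansen and Johansson.
An operator which kills cusp forms therefore factors through a complex in degrees $\leq d$ supported in codimension $d+1$, and a Koszul complex shows that it is zero.

The argument still works if one discards a set of cusp forms of density zero.
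For the remaining forms, the spin Galois representation and the Cayley--Hamilton identity can be extracted from the congruence relation (Section \ref{sec:generic}).
We never count points on Siegel varieties.

\subsection{Earlier work}

\subsubsection{Galois representations}

For $n \geq 3$, $\GSpin_{2n+1}$-valued representations in characteristic zero were constructed by Kret and Shin \cite{KS} for cusp forms with a Steinberg component, and by Taïbi \cite[Theorem 2]{Taibi} in level one.
Theorem \ref{thm:1} (1) needs neither hypothesis.
From these papers we take the idea of comparing the known $\SO_{2n+1}$-valued representation with the cohomology of the Siegel variety.
For torsion classes, Scholze \cite{Scholze} constructs the standard determinant, of dimension $2n+1$, modulo a nilpotent ideal.
Hecke algebras in the derived category are studied in \cite{NT}, and the nilpotent ideal is removed for general linear groups in the cases treated in \cite{CGJ}.
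Scholze's congruences pass through coherent cohomology over an $\ell$-adic field, so they do not keep track of the action of $\GalQ$.

\subsubsection{The Galois action on torsion}

The congruence relation says that each single Frobenius element satisfies a polynomial equation.
For $n=1$ and irreducible $\rho_\xi$ this determines the constituents of $H_\xi$, by an argument of Mazur refined by Boston, Lenstra and Ribet \cite{BLR}.
In higher dimension such equations do not suffice: every element of $\SO_3$ has the eigenvalue $1$, yet the standard representation has no trivial constituent.
Emerton and Gee \cite{EG} study the question for unitary Shimura varieties, under hypotheses on the Galois representation.
In characteristic zero, Nekovář \cite{Nek} combines the congruence relation with minuscule weights, and Section \ref{sec:CH} is in the same spirit.

\subsubsection{Vanishing theorems}

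Cohomology below the middle degree vanishes at \emph{generic} maximal ideals, by work of Caraiani and Scholze \cite{CS}, Koshikawa \cite{Kos}, and Yang and Zhu \cite{YZ}, among others.
A'Campo, Hevesi, Thorne and Whitmore \cite[\S 2]{AHTW} prove a quantitative version for unitary groups, in which the annihilator is an unramified Hecke operator.
Theorem \ref{thm:4} is an analogue with a diamond operator, which can be made to vary in a flat family at any maximal ideal.
Like Koshikawa, we prove vanishing by showing that only the ordinary locus contributes.
The use of Oort--Tate theory and of torus actions on local models in level $\Gamma_1(q)$ is found in \cite{HR} and \cite{HLS}.
Our auxiliary primes are modelled on those of Taylor and Wiles, used for complexes in \cite{CG}.
Limit multiplicities were combined with Iwasawa algebras in \cite{CE}.

\subsection{Disclaimer}

We do not determine the multiplicities of the constituents of $\spin \circ \rho_\xi$ in $H_\xi$, and we prove nothing about $\rho_\xi$ at the primes dividing $N$.
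Theorems \ref{thm:3} and \ref{thm:4} are independent of endoscopy.
Theorems \ref{thm:1} and \ref{thm:2} use Arthur's classification for $\Sp_{2n}$ \cite{Arthur}, only through Theorem \ref{thm:SO}.
For its dependence on the weighted fundamental lemma see \cite[\S 1.6]{Taibi} and the recent preprint \cite{HD}.

\section{Notations and conventions}

\subsection{Cohomology} \label{sec:coh}

Our conventions for Siegel varieties, local systems and Hecke correspondences are those of \cite[\S\S 4.1--4.3]{Taibi}. We use one letter for a representation and its local system.
Frobenius elements are geometric.
We write $\Gal_N$ for the largest quotient of $\GalQ$ unramified at all primes $p \nmid N$, and $\Dsf(-)$ for derived categories of modules.
The image of $H^i_c$ in $H^i$ is denoted $H^i_!$.
Throughout, $R = \Z/\ell^k$.

For $N$ divisible by $\ell$, let $\Hcal^N$ be the tensor product of the spherical Hecke algebras of $\Gbf(\Q_p)$ for $p \nmid N$, with coefficients in $\Z_\ell$.
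Double cosets with unit similitude factor span a subalgebra $\Hcal^N_{\Sp}$, the Hecke algebra of $\Sp_{2n}$.
Put $\Bcal^N = \Hcal^N[\GalQ]$.
This ring acts on all the complexes below whose level and coefficients involve only primes dividing $N$.
Its action commutes with pullback, with morphisms of coefficients and with Shapiro isomorphisms.

Let $?$ stand for either support condition.
The cover $Y_N \to \Acal_{n,\Qbar}$ is a $\Gbf(\Z/N)$-torsor, and $\Bcal^N$ acts on $R\Gamma_?(Y_N,R)$ in $\Dsf(R[\Gbf(\Z/N)])$.
If $V$ is a finite $R[K/K(N)]$-module then
\begin{equation} \label{eq:descent}
  R\Gamma_?(\Acal_{n,K,\Qbar},V) = R\Gamma \bigl( K/K(N),\, R\Gamma_?(Y_N,R) \otimes^L_R V \bigr).
\end{equation}
For compact supports on a stack we take this as the definition.

We will use the following standard fact, which we call the ghost lemma.
Consider complexes whose cohomology lies in a fixed range of $e$ consecutive degrees. A composite of $e$ morphisms between them, each zero on cohomology, is zero in the derived category.

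\subsection{Satake parameters} \label{sec:Satake}

The dual group of $\Gbf$ is $\GSpin_{2n+1}$, with centre $\Gm$.
The centre acts through the identity character in the faithful representation $\spin$, which has $2^n$ distinct weights.
The projection to $\SO_{2n+1}$ and the spinor norm $\beta$ define a double cover $\GSpin_{2n+1} \to \SO_{2n+1} \times \Gm$ with kernel $\{\pm 1\}$.

If $\xi$ corresponds at $p$ to an unramified representation with Satake parameter $c$, we put $c_p(\xi) = p^{d/2} c^{-1}$.
The inverse accounts for the sign in Kottwitz' representation $r_{-\mu}$.
With this twist the Satake isomorphism is defined over $\Z[1/p]$ \cite[\S 8]{Gross}.
So for each representation $r$ of $\GSpin_{2n+1}$ over $\Z_\ell$ there is a polynomial $H_{r,p} \in \Hcal^N[X]$ such that $\xi(H_{r,p}) = \det(X - r(c_p(\xi)))$ for all $\xi$.

\subsection{Determinants} \label{sec:det}

Let $A$ be a commutative ring and $D: A[\GalQ] \to A$ a determinant \cite{Che}.
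For $g_1, \dots, g_e \in \GalQ$ and indeterminates $X_1, \dots, X_e$, the element $y = \sum_i X_i g_i$ has a characteristic polynomial $\chi_y$.
The coefficients of $\chi_y(y)$, viewed as a polynomial in the $X_i$, belong to $A[\GalQ]$.
As $e$ and the $g_i$ vary they generate the Cayley--Hamilton ideal $\mathrm{CH}(D)$.
By Amitsur's formula, $D$ is determined by the characteristic polynomials of the elements of $\GalQ$, and it is defined over any subring containing their coefficients \cite[Lemma 1.12, Corollary 1.14]{Che}.

\subsection{Cusp forms}

Let $\lambda$ be a dominant weight of $\Gbf$, restricting to $(\lambda_1, \dots, \lambda_n)$ on $\Sp_{2n}$.
We call it regular if $\lambda_1 > \dots > \lambda_n > 0$.
Let $V_\lambda$ be the Weyl module of highest weight $\lambda$ over $\Z_\ell$.
For $\lambda$ regular put
\[ S_\lambda(N) = H^d_!(Y_N, V_\lambda) \otimes \Q_\ell. \]
In regular weight only discrete series contribute to $L^2$-cohomology, and they occur only in the cuspidal spectrum.
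So $S_\lambda(N)$ is the cuspidal cohomology, and it is a semisimple Hecke module.
We need two further facts about it.
The first is the congruence relation \cite[Chapter VII, \S 4]{FC} (see also \cite{DHKZ}):
\begin{equation} \label{eq:ES}
  H_{\spin,p}(\Frob_p) = 0 \text{ on } S_\lambda(N), \qquad \text{for all } p \nmid N.
\end{equation}

\begin{lemm} \label{lem:Plancherel}
  Let $t \in \Hcal^N_{\Sp}$ be non-zero. As $m \to \infty$, the kernel of $t$ on $S_\lambda(N\ell^m)$ has dimension $o(\ell^{m \dim \Gbf})$.
\end{lemm}
\begin{proof}
  Each connected component of $Y_{N\ell^m}$ is the locally symmetric space of $\Sp_{2n}$ of principal level $N \ell^m$, and $t$ acts on each component separately.
  The dimension of $S_\lambda(N\ell^m)$ is $O(\ell^{m \dim \Gbf})$.
  At any finite set of primes not dividing $N$, the Satake parameters of the cuspidal cohomology of $\Sp_{2n}$ of weight $\lambda$ and level $N\ell^m$ become equidistributed for the unramified Plancherel measure \cite[Corollary 1.4 and \S 9]{ST}.
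  This measure is absolutely continuous on the compact dual torus.
  The zero set of the Satake transform of $t$ is closed and has measure zero.
\end{proof}

\section{Cohomology below the middle degree}

\subsection{Statement}

Let $a \geq 1$ and let $q \equiv 1 \bmod \ell^a$ be a prime.
Let $\Delta$ be the quotient of order $\ell^a$ of $\F_q^\times$, and let $\gamma$ be a generator of $\Delta$.
Let $\Bbf \subset \Gbf$ be the stabilizer of a full isotropic flag. It acts on the graded pieces of the flag by characters $t_1, \dots, t_n$.
Define a surjective character
\[ \theta = \prod_{i=1}^n t_i^{3^{i-1}} : \Bbf(\F_q) \longrightarrow \F_q^\times \longrightarrow \Delta. \]
For $N \geq 3$ prime to $q$, let $Y_1(N,q)$ be the quotient of $Y_{Nq}$ by $\ker \theta$.
The group $\Delta$ acts on it.
Recall that $b = (3^n)!$.

\begin{theo} \label{thm:vanish}
  For $i<d$ the group $H^i(Y_1(N,q),R)$ is annihilated by $(\gamma^b-1)^d$.
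\end{theo}

In the proof we work over $\Z_q$. We write $\Psi$ for nearby cycles, and a subscript $s$ for geometric special fibres.

\subsection{Nearby cycles at non-ordinary points}

Let $X$ be the smooth model of $\Acal_{n,K(N)}$ over $\Z_q$.
Let $X_0 \to X$ be the proper morphism which adds an Iwahori level structure.
Thus $X_0$ classifies chains $A_0 \to \dots \to A_n$ of isogenies of degree $q$, where $A_0$ and $A_n$ are principally polarized and the composite pulls back one polarization to $q$ times the other.
Let $G_i$ be the kernel of $A_{i-1} \to A_i$.
On the generic fibre, the $\F_q^\times$-torsor attached to $t_i$ is $G_i \smallsetminus \{0\}$.
Let $\Lcal$ be the local system of free $R[\Delta]$-modules of rank one attached to $\theta$.

\begin{prop} \label{pro:stalk}
  Let $x \in X_0(\overline{\F}_q)$ be a point at which $A_0$ is not ordinary.
  Then $\gamma^b$ acts trivially on $H^j(\Psi \Lcal)_x$ for all $j$.
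\end{prop}
\begin{proof}
  We recall the local model \cite{dJ}, \cite{Haines}.
  For $0 \leq i \leq n$ let $\Lambda_i = \Z_q^{2n}$, with basis $e_1, \dots, e_{2n}$.
  Let $\alpha_i: \Lambda_{i-1} \to \Lambda_i$ multiply $e_i$ by $q$ and fix the other basis vectors.
  The scheme $M^{\mathrm{loc}}$ classifies subbundles $F_i \subset \Lambda_i \otimes \mathcal{O}$ of rank $n$, with $\alpha_i(F_{i-1}) \subset F_i$ and with $F_0$ and $F_n$ Lagrangian.
  There are smooth morphisms $X_0 \leftarrow \widetilde{X}_0 \to M^{\mathrm{loc}}$. The first is a torsor under the Iwahori group scheme and the second is equivariant.
  Over $\widetilde{X}_0$ the chain of the $(\Lambda_i \otimes \mathcal{O})/F_i$ is the chain of the $\Lie A_i$, and the chain of the $F_i$ is that of the $\omega_{A_i^\vee}$.
  The Iwahori orbits in $M^{\mathrm{loc}}_s$ are Schubert cells, so each contains a fixed point of the diagonal torus $T$ of $\Sp_{2n}$.
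  Hence $x$ has a lift $\tilde{x}$ whose image $y$ is given by $F_i = \langle e_j : j \in J_i \rangle$, for certain subsets $J_i$ of $\{1, \dots, 2n\}$.

  Let $U \subset M^{\mathrm{loc}}$ be the $T$-stable open neighbourhood of $y$ on which $(e_j)_{j \notin J_i}$ is a basis of $(\Lambda_i \otimes \mathcal{O})/F_i$ for every $i$.
  Let $f_i \in \mathcal{O}(U)$ be the determinant, in these bases, of the map induced by $\alpha_i$ on the quotients.
  Put $f = \prod_i f_i^{3^{i-1}}$. It is invertible on the generic fibre.
  Let $\Kcal$ be the $R[\Delta]$-local system on $\Gm$ over $\Z_q$ defined by the Kummer cover of degree $q-1$.

  We claim that $\Lcal \simeq f^* \Kcal$ on the generic fibre of the strict henselization $\mathcal{O}$ of $\widetilde{X}_0$ at $\tilde{x}$.
  By \cite{OT}, the algebra of $G_i$ over $\mathcal{O}$ is $\mathcal{O}[Z]/(Z^q - a_i Z)$, and $\F_q^\times$ acts on $Z$ by the Teichmüller character.
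  So $G_i \smallsetminus \{0\}$ is the Kummer torsor of $a_i$.
  The cotangent module of $G_i$ at the origin is $\mathcal{O}/(a_i)$.
  It is also the cokernel of the transpose of $\Lie A_{i-1} \to \Lie A_i$.
  Comparing Fitting ideals shows that $a_i$ is a unit times $f_i$.
  Units of $\mathcal{O}$ are $(q-1)$-th powers, and the claim follows.
  By smooth base change we obtain an $R[\Delta]$-linear isomorphism $(\Psi \Lcal)_x \simeq (\Psi f^* \Kcal)_y$.

  Let $\epsilon_j$ be the weight of $T$ on $e_j$, so that $\epsilon_{2n+1-j} = -\epsilon_j$.
  We have $f_i(tu) = \chi_i(t) f_i(u)$, where
  \[ \chi_i = \sum_{j \notin J_i} \epsilon_j - \sum_{j \notin J_{i-1}} \epsilon_j. \]
  Now $J_{i-1} \smallsetminus \{i\} \subset J_i$. So either $J_i = J_{i-1}$ and $\chi_i = 0$, or $\chi_i = \epsilon_i - \epsilon_j$ for some $j \neq i$.
  In the second case $\chi_i$ is non-zero, and its coordinates in the basis $\epsilon_1, \dots, \epsilon_n$ have absolute value at most $2$.

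  Suppose that all the $J_i$ are equal to one set $J$.
  If $i \in J$ then $\Lie A_{i-1} \to \Lie A_i$ is bijective at $x$, so $G_i$ is étale.
  If $i \notin J$ then $F_{i-1} \to F_i$ is bijective, so $G_i$ is multiplicative.
  The group $A_0[q]$ is an iterated extension of the $G_i$ and their Cartier duals, so $A_0$ is ordinary. This is excluded.

  Therefore some $\chi_i$ is non-zero.
  Consider the largest such $i$. Since $3^{i-1} > 2 \sum_{j<i} 3^{j-1}$, the character $\sum_j 3^{j-1} \chi_j$ has a coordinate $e$ with $0 < |e| < 3^n$.
  The corresponding cocharacter of $T$ gives a smooth action map $\mathrm{act}: \Gm \times U \to U$ which fixes $y$, with $f(zu) = z^e f(u)$.
  On the generic fibre we get $\mathrm{act}^* f^* \Kcal \simeq [e]^* \Kcal \boxtimes_{R[\Delta]} f^* \Kcal$.
  As $\Kcal$ is lisse over $\Z_q$, smooth base change gives
  \[ \mathrm{act}^* \Psi f^* \Kcal \simeq [e]^* \Kcal \boxtimes_{R[\Delta]} \Psi f^* \Kcal. \]
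  Restricting to $\Gm \times \{y\}$, we see that $[e]^* \Kcal \otimes_{R[\Delta]} H^j(\Psi f^* \Kcal)_y$ is constant on $\mathbb{G}_{m,s}$.
  The geometric monodromy group of $[e]^* \Kcal$ is generated by $\gamma^e$.
  So $\gamma^e$ acts trivially on $H^j(\Psi f^* \Kcal)_y$, and $e$ divides $b$.
\end{proof}

\subsection{The ordinary locus and the boundary}

Let $X_1$ be the normalization of $X$ in the model of $Y_1(N,q)$ over $\Q_q$.
Let $Z_0 \subset X_{0,s}$ and $Z_1 \subset X_{1,s}$ be the non-ordinary loci.
We use the following results on models defined by normalization.
\begin{enumerate}
\item The natural map $R\Gamma(Y_1(N,q),R) \to R\Gamma(X_{1,s}, \Psi R)$ is an isomorphism (\cite[Corollary 5.20]{LS1}, \cite[Corollary 4.6]{LS2}).
\item There are a toroidal compactification $j: X_1 \hookrightarrow X_1^{\tor}$ and a proper morphism from it to the minimal compactification $X_1^*$, on which the Hodge line bundle is ample \cite[Proposition 2.2]{LS1}.
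  So the Hasse invariant is invertible on an \emph{affine} open subset $X_1^{*,\mathrm{ord}}$ of $X^*_{1,s}$. Let $Z_1^{\tor}$ be its zero locus in $X^{\tor}_{1,s}$.
\item The completed strict local ring of $X_1^{\tor}$ at a closed boundary point of the special fibre is isomorphic to a completed strict local ring of a product $\overline{E} \times C$. Here $E \subset \overline{E}$ is an affine torus embedding and $C$ is of finite type over $\Z_q$.
  Under this isomorphism $X_1$ corresponds to $E \times C$, and $Z_1^{\tor}$ corresponds to $\overline{E}_s \times Z_C$ for a closed subset $Z_C$ of $C_s$ (\cite[Proposition 2.2]{LS1}, \cite[\S 3.2]{LS3}).
\end{enumerate}

\begin{lemm} \label{lem:inj}
  Restriction $H^i(X_{1,s}, \Psi R) \to H^i(Z_1, \Psi R)$ is injective for $i<d$.
\end{lemm}
\begin{proof}
  We first check that the base change morphism
  \[ (Rj_* \Psi R)|_{Z_1^{\tor}} \longrightarrow Rj_* (\Psi R|_{Z_1}) \]
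  is an isomorphism.
  By Popescu's theorem and smooth base change, $\Psi$ and $Rj_*$ commute with regular base change, in particular with passing to completed strict local rings.
  So by (3) we may replace $X_1^{\tor}$ with $\overline{E} \times C$.
  There $\Psi R$ is the pullback of a complex $\Psi_C$ on $C_s$. By the Künneth formula both sides are $Rj_* R \boxtimes \Psi_C|_{Z_C}$.

  The kernel of the restriction map is therefore a quotient of
  \[ H^i_c(X^{\tor}_{1,s} \smallsetminus Z_1^{\tor}, Rj_* \Psi R) = H^i_c(X_1^{*,\mathrm{ord}}, Rj'_* \Psi R), \]
  where $j'$ is the open immersion of $X_1$ in $X_1^*$.
  To see that this group vanishes for $i<d$ we may assume $R = \F_\ell$.
  The generic fibre is smooth, so $\Psi \F_\ell[d]$ is perverse \cite[\S 4]{Illusie}.
  The functor $Rj'_*$ is left $t$-exact, and so is $R\Gamma_c$ on an affine scheme \cite[\S 4.1]{BBD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
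  Both $X_0$ and $X_1$ are proper over $X$.
  The sheaves $\Lcal$ and $R$ on their generic fibres have the same direct image on the generic fibre of $X$.
  Proper base change gives a $\Delta$-equivariant isomorphism $H^i(Z_1, \Psi R) \simeq H^i(Z_0, \Psi \Lcal)$.
  The second group is filtered by subquotients of the groups $H^{i-j}(Z_0, H^j(\Psi \Lcal))$ for $0 \leq j \leq i$.
  Each of these is killed by $\gamma^b - 1$, by Proposition \ref{pro:stalk}.
  We conclude by (1) and Lemma \ref{lem:inj}.
\end{proof}

\subsection{Arbitrary coefficients} \label{sec:coeff}

Assume now that $\ell \mid N$.
Let $K \supset K(N)$ be contained in some $K(N_0)$ with $N_0 \geq 3$.
Let $Y$ be the Siegel variety over $\Qbar$ obtained by adding Iwahori level at $q$ to $K$.
Put
\[ \Gamma = \Bigl( K \big/ \bigcap_m K(N\ell^m) \Bigr) \times \Delta, \qquad \Lambda = \Z_\ell[[\Gamma]], \qquad \delta = (\gamma^b-1)^{d^2}. \]
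The element $\delta$ is central in $\Lambda$.
The image $U_m$ of $K(N\ell^m)$ in $\Gamma$ is an open normal pro-$\ell$ subgroup, and $Y_1(N\ell^m,q) \to Y$ is a $\Gamma/U_m$-torsor.
For a profinite $\Lambda$-module we define the cohomology of $Y$ as the limit over its finite quotients.

\begin{coro} \label{cor:vanish}
  For every profinite $\Lambda$-module $M$, the element $\delta$ annihilates $H^i(Y,M)$ for $i<d$ and $H^i_c(Y,M)$ for $i>d$.
\end{coro}
\begin{proof}
  We may assume that $M$ is a finite module over some $R[\Gamma/U_m]$.
  This ring is self-injective, so $M$ has a right resolution by finite free modules.
  Hence $H^i(Y,M)$ has a filtration with $i+1$ graded pieces, each a subquotient of a sum of copies of some $H^j(Y_1(N\ell^m,q),R)$ with $j \leq i$.
  Theorem \ref{thm:vanish} gives the first assertion.
  The second follows by Poincaré duality, since replacing $\gamma$ with $\gamma^{-1}$ multiplies $\delta$ by a unit.
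\end{proof}

\section{Lifting to characteristic zero}

\subsection{Interior cohomology in the middle degree}

We keep the notation of Section \ref{sec:coeff}.
Fix a regular weight $\lambda$ and a non-zero $t \in \Hcal^{Nq}_{\Sp}$.
Let $I_m \subset \Bcal^{Nq}$ be the annihilator of $t S_\lambda(Nq\ell^m)$. These ideals decrease with $m$.

\begin{prop} \label{pro:interior}
  Let $M$ be a finite $\Lambda$-module. For $m$ large enough, $\delta^2 I_m$ annihilates $H^d_!(Y,M)$.
\end{prop}
\begin{proof}
  Let $u \in H^d_c(Y,\Lambda)$ and let $v$ be an element of a profinite $\Lambda$-module $E$.
  Denote by $u \cdot v \in H^d_c(Y,E)$ the image of $u$ under the map $\Lambda \to E$ sending $1$ to $v$.
  The $\Gamma$-coinvariants of $\Lambda \mathbin{\widehat{\otimes}} \Lambda$ are identified with $\Lambda$ by $g \otimes g' \mapsto g'^{-1} g$.
  After trivializing the Tate twist, cup product and the trace map give a $\Lambda$-valued pairing $[\,,\,]$ on $H^d_c(Y,\Lambda)$.
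  Suppose that $E$ is finite, or finite free over $\Z_\ell$, and let $E^\vee$ be its Pontryagin or linear dual. By construction the Poincaré pairing satisfies
  \begin{equation} \label{eq:pairing}
    \langle u \cdot v, u' \cdot v' \rangle = \langle [u,u'] v, v' \rangle \qquad (v \in E,\ v' \in E^\vee).
  \end{equation}
  The left-hand side depends on $u \cdot v$ only through its image in $H^d_!(Y,E)$.

  Fix $u$, $u'$ and a sequence of elements $\phi_m \in I_m$.
  We claim that $h_m = [\phi_m u, u']$ tends to zero.
  Since $\Lambda$ is compact, it suffices to show that any limit point $h$ is zero.
  Put $E_j = \Ind_{U_j}^\Gamma V_\lambda$.
  By Shapiro's lemma $H^d_!(Y,E_j) \otimes \Q_\ell$ embeds in $S_\lambda(Nq\ell^j)$.
  For $m \geq j$ the operator $\phi_m$ kills the image of $t$ on this space. So its rank is at most the dimension $\kappa_j$ of the kernel of $t$ on $S_\lambda(Nq\ell^j)$.
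  By \eqref{eq:pairing}, $h_m$ has rank at most $\kappa_j$ on $E_j$. The same then holds for $h$.

  Suppose $h \neq 0$.
  After dividing by a power of $\ell$, we may assume that $h$ has non-zero image in $\F_\ell[\Gamma/U_{j_0}]$ for some $j_0$.
  For $j \geq j_0$, the ring $\F_\ell[\Gamma/U_j]$ is a free right module over the local ring $\F_\ell[U_{j_0}/U_j]$, and $h$ is part of a basis.
  So left multiplication by $h$ on $\F_\ell[\Gamma/U_j]$ has rank at least $[U_{j_0}:U_j] = \ell^{(j-j_0) \dim \Gbf}$.
  Now $E_j/\ell$ is a sum of copies of $\F_\ell[\Gamma/U_j]$, and rank cannot increase under reduction.
  Hence $\kappa_j \geq \ell^{(j-j_0) \dim \Gbf}$, which contradicts Lemma \ref{lem:Plancherel}.
  This proves the claim.

  Write $M$ as a quotient of a finite free $\Lambda$-module.
  By Corollary \ref{cor:vanish}, $\delta$ kills $H^{d+1}_c$ of the kernel.
  So every element of $\delta H^d_c(Y,M)$ is a sum of classes $u \cdot v$ with $v \in M$.
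  Likewise every element of $\delta H^d_c(Y,M^\vee)$ is a sum of classes $u' \cdot v'$.
  These groups are finite, so finitely many $u$ and $u'$ suffice.
  By the claim there is an $m$ such that, for these $u$, $u'$ and all $\phi \in I_m$, the element $[\phi u,u']$ acts by zero on $M$.
  By \eqref{eq:pairing}, $\phi \delta H^d_c(Y,M)$ is orthogonal to $\delta H^d_c(Y,M^\vee)$.
  The transpose of $\delta$ is a unit times $\delta$.
  Poincaré duality now shows that $\phi \delta^2 H^d_c(Y,M)$ maps to zero in $H^d(Y,M)$.
\end{proof}

\subsection{A family containing the trivial representation}

Let $L \geq 1$, $A_1 = R[x]/(x^L)$ and $A_1^+ = R[x]/(x^{L+1})$.
Choose $a \geq 1$ such that $(1+x^2)^{\ell^a} = 1$ in $A_1^+$.
For a prime $q \equiv 1 \bmod \ell^a$, let $\Bbf(\F_q)$ act on $A_1$ and $A_1^+$ through $\theta$ and $\gamma \mapsto 1+x^2$.
Put $\sigma_q = \Ind_{\Bbf(\F_q)}^{\Gbf(\F_q)} A_1$.
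The trivial representation is contained in $\sigma_q/x\sigma_q$, but it is not a direct factor if $\ell$ divides the order of the Weyl group.
A change of lattice, as in Ribet's lemma, corrects this.

\begin{lemm} \label{lem:family}
  There is a representation $\sigma'_q$ of $\Gbf(\F_q)$ on a finite free $A_1$-module such that
  \begin{enumerate}
  \item multiplication by $x$ on $\sigma'_q$ factors through $\sigma_q$, as a morphism of $A_1[\Gbf(\F_q)]$-modules;
  \item the trivial representation $R$ is a direct factor of $\sigma'_q/x\sigma'_q$.
  \end{enumerate}
\end{lemm}
\begin{proof}
  Modulo $x^2$, the representation induced from $A_1^+$ is a permutation representation.
  Choose a basis whose first vector lifts the constant function $1$.
  Separating this vector from the others, $g \in \Gbf(\F_q)$ acts by a block matrix $\left( \begin{smallmatrix} a_g & b_g \\ c_g & d_g \end{smallmatrix} \right)$ with $a_g \equiv 1$ and $c_g \equiv 0$ modulo $x^2$.
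  The column $c_g/x$ is well defined over $A_1$, and it is divisible by $x$.
  Define
  \[ \sigma'_q(g) = \begin{pmatrix} a_g & x b_g \\ c_g/x & d_g \end{pmatrix}. \]
  Block multiplication shows that this is a representation over $A_1$.
  It is block diagonal modulo $x$, which gives (2).
  The block matrices $\mathrm{diag}(1,x): \sigma'_q \to \sigma_q$ and $\mathrm{diag}(x,1): \sigma_q \to \sigma'_q$ are equivariant, which gives (1).
\end{proof}

\subsection{A Koszul complex}

The next lemma is a version, for Artinian rings, of the acyclicity lemma of Peskine and Szpiro.
Let $c \geq 1$, $e = c(d+1)$ and $L = e+1$. Put
\[ A = R[x_0, \dots, x_d]/(x_0^L, \dots, x_d^L), \qquad A' = A/(x_0^e, \dots, x_d^e). \]
We view $R$ as the quotient of $A$ by $(x_0, \dots, x_d)$.

\begin{lemm} \label{lem:Koszul}
  Let $G$ be a finite group and $P \to C$ a morphism in $\Dsf^b(A[G])$.
  Assume that the cohomology of $P$ lies in degrees $0, \dots, d$ and is killed by every $x_j^c$.
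  Assume that the cohomology of $C \otimes^L_A A'$ lies in degrees $\geq 0$.
  Then the composite $P \to C \to C \otimes^L_A R$ is zero.
\end{lemm}
\begin{proof}
  Let $\mathrm{Kos}_j$ be the complex $[x_j^e: A \to A]$ in degrees $0$ and $1$, with its projection to $A$.
  Let $\mathrm{Kos}$ be the tensor product of the $\mathrm{Kos}_j$.
  By the ghost lemma $x_j^e$ acts by zero on $P$, so $\mathrm{Kos}_j \otimes_A P \to P$ has a section.
  It follows by induction that $\mathrm{Kos} \otimes_A P \to P$ has a section.
  Hence $P \to C$ factors through $\mathrm{Kos} \otimes_A C \to C$.

  The morphism $\mathrm{Kos} \to A \to R$ is the tensor product over $R$ of $d+1$ copies of $[x^e: A_1 \to A_1] \to R$.
  As $L = e+1$, each copy factors through the quotient complex $[x^e: A_1/(x) \to A_1]$.
  The latter has $R$-free terms and is quasi-isomorphic to the free $R$-module $A_1/(x^e)$ placed in degree $1$.
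  So $\mathrm{Kos} \to R$ factors in $\Dsf(A)$ through $A'[-d-1]$.
  Our composite therefore factors through $(C \otimes^L_A A')[-d-1]$.
  This complex lies in degrees $>d$, so it receives no non-zero morphism from $P$.
\end{proof}

\subsection{The lifting theorem}

We need the following result, which is \cite[Theorem 1.4]{HJ} for the group $\Gbf$. Its part on compact supports is due to Scholze \cite{Scholze}.
Completed cohomology at $\ell$, with or without compact supports, vanishes above degree $d$, and the map from the first to the second is surjective in degree $d$.
By the universal coefficient sequence the same holds with coefficients in $R$.

\begin{theo} \label{thm:lift}
  There is an integer $a$, depending only on $n$, $\ell$ and $k$, with the following property.
  Let $N \geq 3$ be a multiple of $\ell$.
  Let $Q$ be a product of $d+1$ distinct primes congruent to $1$ modulo $\ell^a$ and not dividing $N$.
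  Let $\lambda$ be a regular weight and $t \in \Hcal^{NQ}_{\Sp}$ a non-zero element.
  If $m$ is large enough, then every $\phi \in \Bcal^{NQ}$ which annihilates $t S_\lambda(NQ\ell^m)$ acts by zero on $R\Gamma(Y_N,R)$ and on $R\Gamma_c(Y_N,R)$ in $\Dsf(R[\Gbf(\Z/N)])$.
\end{theo}
\begin{proof}
  The series $((1+x^2)^b-1)^{2d^2} \in R[[x]]$ is non-zero modulo $\ell$, and $\ell$ is nilpotent in $R$. So this series divides $x^{c-1}$ for some $c \geq 1$.
  This $c$ determines $L$ and $A$ as in Lemma \ref{lem:Koszul}, and then $a$ as in Lemma \ref{lem:family}.
  Write $Q = q_0 \cdots q_d$ and put
  \[ M = \sigma'_{q_0} \otimes_R \dots \otimes_R \sigma'_{q_d}. \]
  This is a representation of $\Gbf(\Z/Q)$ on a free $A$-module, with $x_j$ acting on the factor $\sigma'_{q_j}$.
  It defines a local system on $\Acal_n$, so we have complexes
  \[ C_m = R\Gamma(Y_{N\ell^m}, M) \in \Dsf^b(A[\Gbf(\Z/N\ell^m)]). \]
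  Let $I_m \subset \Bcal^{NQ}$ be the annihilator of $t S_\lambda(NQ\ell^m)$.
  We establish three properties.
  \begin{enumerate}
  \item[(a)] For all $m$ and $j$, $x_j^c$ annihilates $H^i(C_m)$ when $i<d$.
  \item[(b)] For each $m$ there is an $m'$ such that $x_j^c I_{m'}$ annihilates $H^d_!(Y_{N\ell^m},M)$ for all $j$.
  \item[(c)] The group $\varinjlim_m H^i(C_m)$ is zero for $i>d$, and for $i=d$ it equals $\varinjlim_m H^d_!(Y_{N\ell^m},M)$.
  \end{enumerate}
  Let $M_j$ be obtained from $M$ by replacing $\sigma'_{q_j}$ with $\sigma_{q_j}$.
  Multiplication by $x_j$ on $M$ factors through $M_j$.
  By Shapiro's lemma, the cohomology of $Y_{N\ell^m}$ with coefficients in $M_j$ is of the type studied in Section \ref{sec:coeff}, with $(K,N,q)$ replaced by $(K(N\ell^m), N\ell^m Q/q_j, q_j)$.
  On these coefficients $\gamma$ acts by $1+x_j^2$, so $\delta^2$ divides $x_j^{c-1}$.
  Thus (a) follows from Corollary \ref{cor:vanish}, and (b) from Proposition \ref{pro:interior}.

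  Property (c) holds for every finite $R[\Gbf(\Z/Q)]$-module in place of $M$.
  For free modules it is the result of \cite{HJ} recalled above.
  In general, write the module as a quotient of a free one.
  Vanishing follows by descending induction on $i$.
  The limit in degree $d$ is then a right exact functor of the coefficients, which gives the second part of (c).

  By (c) and the ghost lemma there is an $m_1$ such that pullback $\tau_{>d} C_0 \to \tau_{>d} C_{m_1}$ is zero.
  Here and below, complexes are inflated to the larger group.
  Then $C_0 \to C_{m_1}$ factors through $\tau_{\leq d} C_{m_1}$.
  By (c) again there is an $m_2 \geq m_1$ such that $H^d(C_{m_1})$ maps into $H^d_!(Y_{N\ell^{m_2}},M)$.
  Let $m'$ be given by (b) for $m_2$, and let $\phi \in I_{m'}$.

  Let $H' \subset H^d(C_{m_2})$ be the submodule killed by all the $x_j^c$.
  Let $P$ be the fibre of
  \[ \tau_{\leq d} C_{m_2} \longrightarrow (H^d(C_{m_2})/H')[-d]. \]
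  By (a), $P$ satisfies the hypothesis of Lemma \ref{lem:Koszul}.
  Pullback followed by $\phi$ is a morphism $\tau_{\leq d} C_{m_1} \to \tau_{\leq d} C_{m_2}$ which sends $H^d$ into $H'$.
  A morphism from a complex in degrees $\leq d$ to a module placed in degree $d$ is determined by its effect on $H^d$.
  So this morphism lifts to $P$.
  Hence the morphism $\psi: C_0 \to C_{m_2}$ given by pullback followed by $\phi$ factors through $P$.

  Since $M$ is free over $A$, we have $C_m \otimes^L_A B = R\Gamma(Y_{N\ell^m}, M \otimes_A B)$ for every quotient $B$ of $A$.
  In particular $C_{m_2} \otimes^L_A A'$ lies in degrees $\geq 0$.
  By Lemma \ref{lem:Koszul}, the composite of $\psi$ with $C_{m_2} \to C_{m_2} \otimes^L_A R$ is zero.
  By adjunction, $\psi \otimes^L_A R$ is zero in $\Dsf(R[\Gbf(\Z/N\ell^{m_2})])$.
  The trivial representation is a direct factor of $M \otimes_A R$.
  So the composite
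  \[ R\Gamma(Y_N,R) \xrightarrow{\ \phi\ } R\Gamma(Y_N,R) \longrightarrow R\Gamma(Y_{N\ell^{m_2}},R) \]
  is zero in the same category.
  Inflation is left adjoint to derived invariants under $K(N)/K(N\ell^{m_2})$, and this adjunction takes the composite to $\phi$.
  So $\phi$ acts by zero on $R\Gamma(Y_N,R)$ in $\Dsf(R[\Gbf(\Z/N)])$.

  Finally we treat compact supports.
  Transposition for the Poincaré pairing is given by an anti-involution $\dagger$ of $\Bcal^{NQ}$. It inverts double cosets, and inverts Galois elements up to a power of the cyclotomic character.
  Let $\lambda^\vee$ be the dual weight.
  Then $\phi$ annihilates $t S_\lambda(NQ\ell^m)$ if and only if $\phi^\dagger$ annihilates $t^\dagger S_{\lambda^\vee}(NQ\ell^m)$.
  The result for $R\Gamma_c$ thus follows by duality from the result for $R\Gamma$, applied to $\lambda^\vee$ and $t^\dagger$.
\end{proof}

\section{Spin Galois representations for generic cusp forms} \label{sec:generic}

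In this section algebraic groups are over $\Qlbar$.

\subsection{The monodromy of the standard representation}

Let $\lambda$ be regular, and let $\mu_\lambda$ be the cocharacter $(\lambda_1+n, \dots, \lambda_n+1)$ of $\SO_{2n+1}$.
We start from the following known result.

\begin{theo} \label{thm:SO}
  Let $\xi: \Hcal^N \to \Qlbar$ occur in $S_\lambda(N) \otimes \Qlbar$.
  There is a continuous semisimple morphism $\rho^{\SO}_\xi: \Gal_N \to \SO_{2n+1}(\Qlbar)$ such that, for every $p \nmid N$, the semisimple part of $\rho^{\SO}_\xi(\Frob_p)$ lies in the image of $c_p(\xi)$.
  It is Hodge--Tate at $\ell$ with cocharacter $\mu_\lambda$, and its standard representation is pure of weight zero.
\end{theo}
\begin{proof}
  Restrict to $\Sp_{2n}$ and consider the parameter $\bigoplus_i \pi_i[d_i]$ given by \cite[Theorem 1.5.2]{Arthur}.
  The weights of $\mu_\lambda$ in the standard representation differ by at least $2$, so every $d_i$ equals $1$.
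  The $\pi_i$ have Galois representations \cite{CH}, which are orthogonal \cite[Corollary 1.3]{BC11} and pure \cite{Clozel}.
  We take their sum, as in \cite[Theorem 5.2.1]{Taibi}. Its determinant is trivial on Frobenius elements.
\end{proof}

The group $\SO_{2n+1}$ has finitely many conjugacy classes of connected semisimple subgroups $\Sbf$, the trivial one included.
For each of them let $\Tbf_\Sbf$ be a maximal torus of the centralizer of $\Sbf$.

\begin{defi}
  A regular weight $\lambda$ is \emph{very regular} if $\mu_\lambda$ is not conjugate into any of the groups $\Sbf$ or $\Sbf \Tbf_\Sbf$ which have rank less than $n$.
\end{defi}

This condition excludes finitely many proper subspaces, so very regular weights exist. We fix one.

Let $w = 2^n n!$ be the order of the Weyl group.
On the diagonal torus of $\SO_{2n+1}$ consider the Weyl-invariant function
\[ \prod_{v \in \{-2, \dots, 2\}^n \smallsetminus \{0\}} \bigl( (z_1^{v_1} \cdots z_n^{v_n})^w - 1 \bigr). \]
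It extends to a class function on $\SO_{2n+1}$, and it is the Satake transform of a non-zero element $t_p \in \Hcal^N_{\Sp}$ for each $p \nmid N$.
We call an element of $\SO_{2n+1}$, or any of its lifts to $\GSpin_{2n+1}$, \emph{generic} if this function does not vanish at it.
If $g$ is generic, then $g^w$ has distinct eigenvalues in the standard representation, and no two eigenvalues of $\spin(g)$ are opposite.

By the Hermite--Minkowski theorem, $\Gal_N$ has finitely many quotients of order at most $w$.
So there is a finite set $P_0(N)$ of primes not dividing $N$ whose Frobenius classes cover each of these quotients.
We choose it to depend only on the set of primes dividing $N$.
We call $\xi$ \emph{generic} if $\xi(t_p) \neq 0$ for all $p \in P_0(N)$.

\begin{lemm} \label{lem:monodromy}
  If $\xi$ is generic, the Zariski closure $\Hbf$ of the image of $\rho^{\SO}_\xi$ is connected and semisimple of rank $n$.
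\end{lemm}
\begin{proof}
  The group $\Hbf^0$ is reductive. By Sen's theorem we may assume that it contains the image of $\mu_\lambda$.
  Let $\Sbf$ be its derived group, and choose $\Tbf_\Sbf$ to contain its connected centre.
  Then $\Hbf' = \Sbf \Tbf_\Sbf$ contains $\Hbf^0$, so it has rank $n$.
  The connected centralizer of $\Hbf^0$ centralizes the regular cocharacter $\mu_\lambda$, so it is a torus.
  It contains $\Tbf_\Sbf$ and centralizes $\Sbf$, so it equals $\Tbf_\Sbf$.
  It follows that $\Hbf$ normalizes $\Hbf'$.

  The quotient by $\Hbf'$ of its normalizer is a subquotient of the Weyl group.
  Let $p \in P_0(N)$ and $g = \rho^{\SO}_\xi(\Frob_p)$.
  Then $g^w$ lies in $\Hbf'$ and has distinct eigenvalues.
  Its centralizer in $\SO_{2n+1}$ is therefore a maximal torus of $\Hbf'$, and so $g \in \Hbf'$.
  By the choice of $P_0(N)$ we get $\Hbf \subset \Hbf'$.

  For a character $\chi$ of $\Hbf'$, the Galois character $\chi \circ \rho^{\SO}_\xi$ is Hodge--Tate.
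  So it is a power of the cyclotomic character times a character of finite order.
  By purity the power is trivial, that is $\langle \chi, \mu_\lambda \rangle = 0$.
  Hence $\mu_\lambda$ takes values in $\Sbf$.
  So $\Sbf$ has rank $n$, and $\Sbf = \Hbf = \Hbf'$.
\end{proof}

\subsection{The spin lift and the Cayley--Hamilton identity} \label{sec:CH}

\begin{prop} \label{pro:generic}
  Let $\xi$ be a generic character occurring in $S_\lambda(N) \otimes \Qlbar$, and let $W$ be its eigenspace.
  There is a continuous lift $\rho_\xi: \Gal_N \to \GSpin_{2n+1}(\Qlbar)$ of $\rho^{\SO}_\xi$ with the following properties.
  \begin{enumerate}
  \item If $p \nmid N$ and $\xi(t_p) \neq 0$, then $\rho_\xi(\Frob_p) \in c_p(\xi)$.
    These primes are those whose Frobenius class lies in a certain dense open subset $\Omega_\xi$ of $\Gal_N$.
  \item The Cayley--Hamilton ideal of the determinant of $\spin \circ \rho_\xi$ annihilates $W$.
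  \end{enumerate}
\end{prop}
\begin{proof}
  The number $\beta(c_p(\xi))$ is a fixed integral power of $p$ times the value at $p$ of a Dirichlet character modulo $N$, as one sees from the central character.
  So it equals $\omega(\Frob_p)$ for a continuous character $\omega$ of $\Gal_N$.
  Let $\Mbf \subset \Hbf \times \Gm \times \GL(W)$ be the smallest algebraic subgroup containing the image of $\Gal_N$ under $(\rho^{\SO}_\xi, \omega, W)$ and the torus $\{(1,z^2,z)\}$.
  It surjects onto $\Hbf \times \Gm$.
  Let $\widetilde{\Hbf}$ be the preimage of $\Hbf$ in $\GSpin_{2n+1}$, a double cover of $\Hbf \times \Gm$.
  Let $\widetilde{\Mbf}$ be the fibre product of $\Mbf$ and $\widetilde{\Hbf}$ over $\Hbf \times \Gm$.

  Consider the closed subset $\Sigma$ of pairs $(g,h) \in \widetilde{\Mbf}$ such that $g$, acting on $W$, satisfies the characteristic polynomial of $\spin(h)$.
  The image of $\Sigma$ in $\Mbf$ is closed and stable under the torus above.
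  By \eqref{eq:ES} it contains all Frobenius elements.
  So it is all of $\Mbf$, and
  \[ \widetilde{\Mbf} = \Sigma \cup (1,-1) \Sigma. \]
  In particular, an element of the kernel of $\Mbf \to \Hbf \times \Gm$ is unipotent up to the factor $(1,1,-1)$.
  Unipotent elements lie in $\Mbf^0$, and so does $(1,1,-1)$.
  As $\Hbf$ is connected, we deduce that $\Mbf$ is connected.

  Since $W \neq 0$ we have $(1,-1) \notin \Sigma$.
  The irreducible variety $\widetilde{\Mbf}^0$ contains the identity, so it is not contained in $(1,-1)\Sigma$. Hence it is contained in $\Sigma$.
  It therefore does not contain $(1,-1)$, and it maps isomorphically onto $\Mbf$.
  We obtain a surjective morphism $s: \Mbf \to \widetilde{\Hbf}$ such that
  \begin{equation} \label{eq:onebyone}
    \text{each } g \in \Mbf \text{ satisfies on } W \text{ the characteristic polynomial of } \spin(s(g)).
  \end{equation}
  The kernel of $s$ is unipotent and acts faithfully on $W$.
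  Define $\rho_\xi$ as the composite of $\Gal_N \to \Mbf(\Qlbar)$ with $s$.

  We prove (1).
  If $\xi(t_p) \neq 0$ then $\rho_\xi(\Frob_p)$ is generic, hence semisimple, and it lies in $c_p(\xi)$ or in $-c_p(\xi)$.
  By \eqref{eq:ES} and \eqref{eq:onebyone}, an eigenvalue of $\Frob_p$ on $W$ is an eigenvalue of both $\spin(c_p(\xi))$ and $\spin(\rho_\xi(\Frob_p))$.
  Genericity then rules out the minus sign.
  Let $\Omega_\xi$ be the open set of elements with generic image under $\rho^{\SO}_\xi$.
  The non-generic elements form a proper closed subset of $\Hbf$, because $\Hbf$ has rank $n$.
  Every non-empty open subset of $\Gal_N$ has Zariski dense image in $\Hbf$, because $\Hbf$ is connected.
  So $\Omega_\xi$ is dense.

  We prove (2).
  Let $\Tbf$ be a maximal torus of $\Mbf$. The morphism $s$ identifies it with a maximal torus of $\GSpin_{2n+1}$.
  By \eqref{eq:onebyone}, the weights of $\Tbf$ on $W$ are weights of $\spin$.
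  The centralizer of $\Tbf$ in $\Mbf$ is the product of $\Tbf$ with a subgroup of $\ker s$.
  Let $u$ lie in this subgroup, and choose $z \in \Tbf$ with distinct eigenvalues in $\spin$.
  By \eqref{eq:onebyone} the element $zu$ acts semisimply on $W$, so $u=1$.
  Thus the zero weight space of $\Tbf$ in $\Lie \Mbf$ is $\Lie \Tbf$.

  Let $B$ be the algebra generated by $\Mbf$ in $\End(W \oplus \spin)$.
  It is the image of the enveloping algebra of $\Lie \Mbf$.
  It contains the projectors $e_\nu$ onto the weight spaces, for the $2^n$ weights $\nu$ of $\spin$, and these sum to $1$.
  The weights $\nu$ are the vertices of a cube.
  Given $\nu$, choose a real linear form on $X^*(\Tbf)$ whose maximum on these vertices is attained only at $\nu$, and which vanishes on no non-zero weight of $\Lie \Mbf$.
  Its sign gives a decomposition $\Lie \Mbf = \mathfrak{n}^- \oplus \Lie \Tbf \oplus \mathfrak{n}^+$, with $\mathfrak{n}^+ e_\nu = 0$ and $e_\nu \mathfrak{n}^- = 0$.
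  By the Poincaré--Birkhoff--Witt theorem,
  \[ e_\nu B e_\nu = \Qlbar\, e_\nu. \]
  For $y \in B$, the sum of the scalars $e_\nu y e_\nu$ is the trace of $y$ on $\spin$, which is a central function.
  So $B$ is a generalized matrix algebra of type $(1, \dots, 1)$ in the sense of Bellaïche and Chenevier.
  Such an algebra embeds, compatibly with traces, in the algebra of $2^n \times 2^n$ matrices over a commutative $\Qlbar$-algebra \cite[\S 1.3, Proposition 1.3.13]{BC09}.
  Hence every element of $B$ satisfies its characteristic polynomial on $\spin$.
  As $\Qlbar$ is infinite, this proves (2).
\end{proof}

\section{Applications}

\subsection{Determinants over the derived Hecke algebra}

Let $N \geq 3$ be a multiple of $\ell$.
Let $\T(N,R)$ be the image of $\Hcal^N$ in the endomorphism ring of $R\Gamma_?(Y_N,R)$ in $\Dsf(R[\Gbf(\Z/N)])$. It is a finite ring.

\begin{theo} \label{thm:det}
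  For each representation $r$ of $\GSpin_{2n+1}$ over $\Z_\ell$ there is a unique continuous determinant $D_r$ of $\Gal_N$ over $\T(N,R)$ for which $\Frob_p$ has characteristic polynomial $H_{r,p}$ for all $p \nmid N$.
  The ideal $\mathrm{CH}(D_{\spin})$ of $\T(N,R)[\GalQ]$ acts by zero on $R\Gamma_?(Y_N,R)$ in $\Dsf(R[\Gbf(\Z/N)])$.
\end{theo}

Theorem \ref{thm:2} follows from this and \eqref{eq:descent}, after replacing $N$ with a power of $N$ so that $K(N)$ acts trivially on $V$.

\begin{proof}
  Uniqueness follows from Chebotarev's theorem.
  Let $P$ be a finite set of primes not dividing $N$, large enough that the Hecke operators at $P$ generate $\T(N,R)$.
  Choose $Q$ as in Theorem \ref{thm:lift}, with no prime factor in $P$.
  Apply that theorem to our very regular weight $\lambda$ and to
  \[ t = \prod_{p \in P \cup P_0(NQ)} t_p, \]
  and let $m$ be the resulting integer.
  Let $\T'$ be the image of $\Hcal^{NQ}$ in the endomorphisms of $t S_\lambda(NQ\ell^m)$.
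  It is finite and flat over $\Z_\ell$.
  It embeds in $\prod_\xi \Qlbar$, where $\xi$ runs over the eigencharacters of $S_\lambda(NQ\ell^m)$ with $\xi(t) \neq 0$. All of these are generic.
  Theorem \ref{thm:lift} provides a surjection $\T' \to \T(N,R)$.

  The representations $r \circ \rho_\xi$ define a continuous determinant of $\Gal_{NQ}$ over $\prod_\xi \Qlbar$.
  If $\Frob_p$ lies in the dense open set $\bigcap_\xi \Omega_\xi$, then its characteristic polynomial is $H_{r,p}$.
  This applies in particular to all $p \in P$.
  These Frobenius elements are dense and $\T'$ is closed, so the determinant is defined over $\T'$.
  Let $D_r$ be its image over $\T(N,R)$.

  The determinants obtained from two choices $(P,Q)$ and $(P',Q')$ agree on all Frobenius elements in a dense open subset of $\Gal_{NQQ'}$. So they are equal.
  Taking $Q'$ prime to $Q$ shows that $D_r$ factors through $\Gal_N$.
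  Enlarging $P$ shows that $\Frob_p$ has characteristic polynomial $H_{r,p}$ for every $p \nmid N$.

  Now take $r = \spin$.
  The generators of the Cayley--Hamilton ideal in $\T'[\GalQ]$ annihilate $t S_\lambda(NQ\ell^m)$, by Proposition \ref{pro:generic} (2).
  Lift them to $\Bcal^{NQ}$. By Theorem \ref{thm:lift} they act by zero on $R\Gamma_?(Y_N,R)$.
  Their images generate $\mathrm{CH}(D_{\spin})$.
\end{proof}

\begin{coro} \label{cor:tensor}
  In the setting of Theorem \ref{thm:2}, let $\mfrak$ be a maximal ideal of $\T$ modulo which $D$ is absolutely irreducible.
  There is a continuous representation $\rho: \Gal_N \to \GL_{2^n}(\T_\mfrak)$ with determinant $D$.
  For every $i$ there is a $\T_\mfrak$-module $M^i$, with trivial Galois action, such that $H^i(C)_\mfrak \simeq M^i \otimes_{\T_\mfrak} \rho$.
\end{coro}
\begin{proof}
  The residue field is finite, so \cite[Theorem 2.22]{Che} identifies the quotient of $\T_\mfrak[\GalQ]$ by $\mathrm{CH}(D)$ with the matrix algebra $M_{2^n}(\T_\mfrak)$.
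  By Theorem \ref{thm:2} this algebra acts on $H^i(C)_\mfrak$, and we apply Morita equivalence.
\end{proof}

\subsection{$\GSpin$-valued representations and the constituents of cohomology} \label{sec:proof1}

\begin{proof}[Proof of Theorem \ref{thm:1}]
  We first prove (1) for $F = \Flbar$.
  The representation $V$ is defined over a finite field.
  After replacing $N$ with a power of $N$, \eqref{eq:descent} shows that $\xi$ factors through $\T(N,\F_\ell)$.
  So it defines a character of a ring $\T'$ as in the proof of Theorem \ref{thm:det}.
  Since $\T'$ is finite and flat over $\Z_\ell$, this character lifts to some $\xi': \T' \to \overline{\Z}_\ell$.
  Conjugate $\rho_{\xi'}$ into $\GSpin_{2n+1}(\overline{\Z}_\ell)$, and let $\rho_\xi$ be the semisimplification of its reduction \cite[\S 4]{BHKT}.
  For every $r$, the determinant of $r \circ \rho_\xi$ is $\xi \circ D_r$.

  The kernel of $\GalQ \to \Gal_N$ therefore acts unipotently in the faithful representation $\spin \circ \rho_\xi$.
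  Its image under $\rho_\xi$ is a normal unipotent subgroup of a completely reducible group, so it is trivial by the Borel--Tits theorem \cite{BT}.
  Thus $\rho_\xi$ is unramified away from $N$.
  The characters of the representations $r$ separate semisimple conjugacy classes, so $\rho_\xi(\Frob_p)$ has semisimple part in $c_p(\xi)$ for all $p \nmid N$.

  Next we prove (1) for $F = \Qlbar$.
  We may assume that $K = K(N)$.
  Choose a model of $V$ over a finite extension of $\Q_\ell$ and a stable lattice $V^\circ$ in it.
  Let $H^\circ$ be the corresponding cohomology group, and let $\T$ be the image of $\Hcal^N$ in $\End(H^\circ)$.
  The group $H^\circ/\ell^k$ embeds in the cohomology of $V^\circ/\ell^k$.
  So $\T$ is an inverse limit of quotients of rings $\T(N^j,\Z/\ell^k)$.
  Passing to the limit in Theorem \ref{thm:det}, we obtain continuous determinants $D_r$ over $\T$, and $\mathrm{CH}(D_{\spin})$ annihilates $H^\circ$.
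  Moreover, a polynomial relation over $\Z_\ell$ between traces which holds in all the rings $\T'$ also holds in $\T$.

  Choose representations $r_1 = \spin, r_2, \dots, r_f$ whose characters generate the ring of class functions.
  They embed $\GSpin_{2n+1}$ in $\mathbf{L} = \prod_i \GL(r_i)$.
  The determinants $\xi \circ D_{r_i}$ come from a continuous semisimple morphism $\rho: \Gal_N \to \mathbf{L}(\Qlbar)$.
  Its image is a compact $\ell$-adic Lie group, so it has topological generators $\rho(g_1), \dots, \rho(g_e)$.
  The morphism of quotients by simultaneous conjugation
  \[ \GSpin_{2n+1}^e /\!/ \GSpin_{2n+1} \longrightarrow \mathbf{L}^e /\!/ \mathbf{L} \]
  is finite \cite{Vinberg}.
  Its image is thus closed, and it is cut out by polynomials over $\Z_\ell$ in the traces of words.
  These polynomials vanish at $(g_1, \dots, g_e)$ in each ring $\T'$, hence in $\T$.
  So $(\rho(g_i))_i$ has the same invariants as a tuple in $\GSpin_{2n+1}(\Qlbar)$ with closed orbit.
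  A tuple has closed orbit if and only if the algebraic group that it generates is reductive \cite{Richardson}.
  Both tuples therefore have closed $\mathbf{L}$-orbits, and so they are conjugate.
  Hence a conjugate $\rho_\xi$ of $\rho$ takes values in $\GSpin_{2n+1}(\Qlbar)$. It has the required properties.

  Finally we prove (2), for both fields.
  Choose a composition series of $H_\xi$ for the joint action of $\Hcal^N$ and $\GalQ$.
  On each factor $\Hcal^N$ acts through $\xi$.
  So each factor is a simple module over $F[\GalQ]/\mathrm{CH}(D)$, where $D$ is the determinant of $\spin \circ \rho_\xi$.
  An element of the kernel of $D$ has characteristic polynomial $X^{2^n}$.
  So this kernel becomes a nil ideal modulo $\mathrm{CH}(D)$, and it annihilates every simple module.
  By \cite[Theorem 2.12]{Che} it is also the kernel of the semisimplification of $\spin \circ \rho_\xi$.
  Each factor is therefore a constituent of $\spin \circ \rho_\xi$.
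\end{proof}

\end{document}
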